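# The limit profile of random walk on near-critical random graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathcal C_1$ be the largest component of $\mathcal G(n,p)$ with $p=(1+\varepsilon)/n$. Ding, Lubetzky and Peres showed that when $\varepsilon\to0$ and $\varepsilon^3n\to\infty$, the lazy random walk on $\mathcal C_1$ has mixing time of order $\varepsilon^{-3}\log^2(\varepsilon^3n)$. We prove that on this time scale the worst-case distance to stationarity converges to a deterministic, continuous, strictly decreasing function, given by a variational problem on trees. This determines the leading constant of the mixing time at every precision. The relaxation time is asymptotic to $144\pi\,\Gamma(1/4)^{-4}\varepsilon^{-3}\log^2(\varepsilon^3n)$. We also obtain the sharp constants for fixed $\varepsilon>0$ and in the slightly subcritical regime.

## 1. Introduction

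The worst-case mixing time of a sparse random graph is decided by its rarest local features. In the giant component $\mathcal C_1$ of $\mathcal G(n,p)$, these are the long paths and large trees that decorate an expanding kernel.

The order of the mixing time is known across the phase transition. Write $p=(1+\varepsilon)/n$. For fixed $\varepsilon>0$ it is $\log^2n$, by Fountoulakis and Reed [FR] and Benjamini, Kozma and Wormald [BKW]. In the critical window it is $n$, by Nachmias and Peres [NP]. Between these regimes, Ding, Lubetzky and Peres [DLP1] proved that it is $\varepsilon^{-3}\log^2(\varepsilon^3n)$. Bounds for general degree sequences were recently given by Addario-Berry, Reed and Yap [ARY].

Sharp asymptotics are known from a *typical* starting vertex when $\varepsilon$ is fixed: Berestycki, Lubetzky, Peres and Sly [BLPS] proved cutoff at a time of order $\log n$. To our knowledge, the leading constant from the worst vertex has not been found in any of the above supercritical regimes. We determine it here.

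Except in Theorem 3, we assume that
$$\text{either }\ \varepsilon\to0\text{ and }\varepsilon^3n\to\infty,\qquad\text{or }\ \varepsilon>0\text{ is fixed}.\tag{1.1}$$
Put
$$\beta=\lim\varepsilon,\qquad L=\log(\varepsilon^3n),\qquad t_n=\varepsilon^{-3}L^2 .$$
For $w\ge0$ and $\ell,m>0$ define
$$\vartheta_\beta(w)=\frac{1+\beta-\log(1+\beta)-\beta w-e^{-\beta w}}{\beta^2}\quad(\beta>0),\qquad \vartheta_0(w)=\frac{1-w^2}2,$$
$$I_\beta(\ell,m)=\sup_{w\ge0}\{w\ell+\vartheta_\beta(w)m\}.$$
In particular, $I_0(\ell,m)=\frac12(m+\ell^2/m)$.

A *trap* $\mathsf T$ is a finite rooted tree in which each edge $e$ is an interval of length $\ell_e>0$ carrying a uniformly spread mass $m_e>0$. Its *cost* is $I_\beta(\mathsf T)=\sum_eI_\beta(\ell_e,m_e)$. Let $\mathsf m$ be the mass measure, and consider the diffusion on $\mathsf T$ with Dirichlet form $\frac14\int f'^2\,dx$ in $L^2(\mathsf m)$. With $\tau$ the hitting time of the root, set
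$$\Psi_\beta(t)=\sup\{\mathbb P_x(\tau>t):\ I_\beta(\mathsf T)\le1,\ x\in\mathsf T\}.$$
Let $d(s)$ be the worst-case total-variation distance to stationarity after $s$ steps of the lazy walk on $\mathcal C_1$.

**Theorem 1 (Limit profile).** *Assume (1.1). The function $\Psi_\beta$ is continuous and strictly decreasing from $1$ to $0$, and*
$$\sup_{t\ge0}\big|d(\lfloor tt_n\rfloor)-\Psi_\beta(t)\big|\to0\quad\text{in probability}.$$
*Hence for every $0<\delta<1$, with high probability (w.h.p.),*
$$t_{\rm mix}(\delta)=\big(\Psi_\beta^{-1}(\delta)+o(1)\big)\,\varepsilon^{-3}\log^2(\varepsilon^3n).$$

In particular, there is no cutoff. The relaxation time and the tail of the profile can be computed explicitly. Let $w_0$ be the zero of $\vartheta_\beta$, and put
$$\kappa_\beta=\Big(\int_0^{\sqrt{w_0}}\sqrt{\vartheta_\beta(u^2)}\,du\Big)^{-2},\qquad a_\beta=\sqrt{\kappa_\beta\,w_0\,\vartheta_\beta(0)} .$$

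**Theorem 2 (Explicit constants).** *Assume (1.1). W.h.p., $t_{\rm rel}=(\kappa_\beta+o(1))t_n$. Moreover,*
$$e^{-t/\kappa_\beta}\le\Psi_\beta(t)\le\tfrac\pi2e^{-t/\kappa_\beta}\quad(t\ge\kappa_\beta/2),\qquad\quad \Psi_\beta(t)\sim a_\beta\,e^{-t/\kappa_\beta}\quad(t\to\infty).$$

Near criticality, a beta integral gives
$$\kappa_0=\frac{144\pi}{\Gamma(1/4)^4}=2.618\ldots,\qquad a_0=\frac{6\sqrt{2\pi}}{\Gamma(1/4)^2}=1.144\ldots,$$
and so $3.6<\Psi_0^{-1}(1/4)<4.9$. For $p=c/n$ with $c>1$ fixed, the theorem reads
$$t_{\rm rel}\sim\Big(\int_0^\infty\big(c-\log c-u^2-e^{-u^2}\big)_+^{1/2}\,du\Big)^{-2}\log^2n .$$

The last theorem sharpens Theorem 2 of [DLP1]. Let $\Phi(t)$ be the supremum, over traps with $I_0(\mathsf T)\le1$ and over starting points, of the total-variation distance at time $t$ between the unkilled diffusion and its stationary law.

**Theorem 3 (The other components).** *Let $p=(1\pm\varepsilon)/n$ with $\varepsilon\to0$ and $\varepsilon^3n\to\infty$. Take maxima over all components, excluding $\mathcal C_1$ when the sign is $+$. The function $\Phi$ is continuous and strictly decreasing from $1$ to $0$, and for each $0<\delta<1$, w.h.p.,*
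$$\max t_{\rm mix}(\delta)=(\Phi^{-1}(\delta)+o(1))t_n,\qquad \max t_{\rm rel}=(\kappa_0/4+o(1))t_n .$$
*For $\delta\le\frac12$ we have $\Phi^{-1}(\delta)<\Psi_0^{-1}(\delta)$, so the giant is w.h.p. the slowest component.*

The proofs show that, with lengths measured in units of $L/\varepsilon$ and masses in units of $L/\varepsilon^2$, the traps occurring in $\mathcal C_1$ are asymptotically those of cost at most $1$. Once the walk has escaped from its initial trap, it mixes in time $o(t_n)$.

Pendant paths are known to govern the gap of the combinatorial Laplacian at logarithmic average degree [DR], and long paths explain the Lifshitz exponent of sparse random graphs [KKM, HMT]. In our regime the extremal object for the gap is a path whose attached trees grow heavier toward its tip.

Two questions remain open. We have no closed form for $\Psi_\beta$ at finite $t$, and we do not know whether paths suffice in its definition. We also do not treat $np\to\infty$.

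## 2. Preliminaries

Constants $c,C>0$ may depend on $\beta$ and may change from line to line. Inequalities involving $n$ are asserted for large $n$.

### 2.1. A model for the giant component

Let $\mu<1$ solve $\mu e^{-\mu}=(1+\varepsilon)e^{-(1+\varepsilon)}$. Then $b:=\log(1/\mu)\asymp1-\mu\asymp\varepsilon$. We write PGW($y$) for the Galton–Watson tree with Poisson($y$) offspring.

**Theorem 2.1** ([DKLP] for $\varepsilon\to0$; [DLP2] for fixed $\varepsilon$). *Under (1.1), an isomorphism-invariant property that holds w.h.p. for the following multigraph $G$ also holds w.h.p. for $\mathcal C_1$.*

1. *Let $\Lambda$ be Gaussian with mean $1+\varepsilon-\mu$ and variance $1/(\varepsilon n)$, or $1/n$ if $\varepsilon$ is fixed. Sample $n$ independent Poisson($\Lambda$) variables, conditioned so that those which are at least $3$ have an even sum. The kernel $\mathcal K$ is the configuration-model multigraph whose degrees are the variables that are at least $3$.*
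2. *Replace each kernel edge $e$ by a path of independent length $\ell_e$, where $\mathbb P(\ell_e=k)=(1-\mu)\mu^{k-1}$.*
3. *Attach an independent PGW($\mu$) tree to every vertex.*

In Section 4 we work with $G$. Let $N=|V(\mathcal K)|$. For $W\subset V(\mathcal K)$, let $\operatorname{vol}W$ be the sum of its kernel degrees, $\bar E(W)$ the set of kernel edges meeting it, and $\partial W$ its edge boundary. W.h.p.,
$$N\asymp|E(\mathcal K)|\asymp e^L,\qquad \max_v\deg_{\mathcal K}v\le L,\qquad |\partial W|\ge c\min(\operatorname{vol}W,\operatorname{vol}W^c)\ \text{ for all }W.\tag{2.1}$$
The first two statements follow from $\Lambda\asymp\varepsilon$ and Poisson estimates. For instance, the expected number of degrees at least $L$ is $O(e^LC^L/\lceil L\rceil!)$. The expansion is [DKLP, Lemma 3.5] when $\varepsilon\to0$, and [BKW, Lemma 5.3] when $\varepsilon$ is fixed.

A given vertex lies in at most $2^k$ connected sets of volume $k$. Indeed, such a set can be explored from that vertex with at most one binary decision per half-edge.

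### 2.2. Mixing and hitting times

Let $P$ be the transition matrix of the lazy walk and $\pi$ its stationary law. Set
$$d_x(s)=\|P^s(x,\cdot)-\pi\|_{\rm TV},\qquad d(s)=\max_xd_x(s),\qquad t_{\rm mix}(\delta)=\min\{s:d(s)\le\delta\}.$$
The relaxation time $t_{\rm rel}$ is the inverse of the spectral gap. Hitting times are denoted $\tau_B$.

The next lemma is a single-vertex form of the relation between mixing and hitting large sets [A, O, PS, BHP].

**Lemma 2.2.** *Let $0<\delta<1$, and let $T\ge1$ be an integer such that $\mathbb E_x\tau_B\le\delta T$ whenever $\pi(B)\ge\delta/4$. Then $d_x(s)\le3\delta$ for $s\ge5T/\delta^2$.*

*Proof.* Fix a set $S$ and let $f_j=P^j\mathbf 1_S$. The spectrum of $P$ lies in $[0,1]$, so $\|f_{j+1}-f_j\|_{L^2(\pi)}\le1/(j+1)$. Therefore $F=\sum_{j=s-T}^{s-1}|f_{j+1}-f_j|$ has $\pi$-mean at most $T/(s-T)\le\delta^2/4$.

By Markov's inequality, $\pi(f_s\le\pi(S)+\delta)\ge\delta/2$ and $\pi(F>\delta)\le\delta/4$. So the set $B=\{f_s\le\pi(S)+\delta,\ F\le\delta\}$ has $\pi(B)\ge\delta/4$. On $B$ we have $f_{s-j}\le\pi(S)+2\delta$ for all $0\le j\le T$. The strong Markov property now gives
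$$P^s(x,S)\le\pi(S)+2\delta+\mathbb P_x(\tau_B>T)\le\pi(S)+3\delta.\qquad\square$$

### 2.3. Poisson Galton–Watson trees

Let $\mathbf P_y$ be the law of the plane PGW($y$) tree $\mathcal T$, where $0<y\le1$. For $y<1$, its size has mean $1/(1-y)$ and variance $y/(1-y)^3$.

Put $\theta(w)=\varepsilon^2\vartheta_\varepsilon(w)$. If $y=e^{-\varepsilon w}$, then $e^{\theta(w)}=ye^{-y}/(\mu e^{-\mu})$. Consequently, every finite plane tree $T$ satisfies
$$\mu\,\mathbf P_\mu(T)\,e^{\theta(w)|T|}=e^{-\varepsilon w}\,\mathbf P_{y}(T).\tag{2.2}$$

We also need the following bounds on the height, uniform in $y\le1$ and $k\ge1$:
$$\mathbf P_y(\operatorname{ht}\ge k)\le Cy^{k/2}/k,\qquad cy^kk^{-2}\le\mathbf P_y(\operatorname{ht}=k)\le Ck^{-2}.\tag{2.3}$$
To see these, let $q_k=\mathbf P_y(\operatorname{ht}\ge k)$ and $p_k=q_k-q_{k+1}$. The recursion $q_{k+1}=1-e^{-yq_k}$ gives
$$q_k\le\frac2{k+2},\qquad q_{k+1}\le yq_k,\qquad ye^{-q_k}p_k\le p_{k+1}\le p_k .$$
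Together with $p_0\ge e^{-1}$, these imply (2.3).

## 3. Diffusion on a trap

In this section we drop the subscript $\beta$. The function $\vartheta$ is concave and strictly decreasing, tends to $-\infty$, and has $\vartheta(0)>0=\vartheta'(0)$.

For a trap, let $R$ be its total length, $M$ its total mass and $\rho$ the density of $\mathsf m$. Write $\mathcal E(f)=\frac14\int f'^2dx$ and $u_t(x)=\mathbb P_x(\tau>t)$. Let $\lambda_1\le\lambda_2\le\cdots$ be the eigenvalues with killing at the root, and $\lambda^\circ$ the least positive eigenvalue without killing.

Multiplying lengths by $s$ and masses by $s'$ multiplies time by $ss'$. If $s=s'$, it multiplies the cost by $s$. By Cauchy–Schwarz,
$$f(x)^2\le4R\,\mathcal E(f)\quad\text{whenever $f$ vanishes somewhere}.\tag{3.1}$$

Every trap of cost at most $1$ satisfies
$$R,M\le C,\qquad 4RM\le\pi^2\kappa/4.\tag{3.2}$$
Indeed, let $w_*$ maximize $w\vartheta(w)$. Then $w_*R+\vartheta(w_*)M\le1$, so $4RM\le1/(w_*\vartheta(w_*))$. Concavity gives $\vartheta(w)\le\vartheta(w_*)(2-w/w_*)$, and integrating yields $\kappa^{-1}\le\frac{\pi^2}4w_*\vartheta(w_*)$.

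### 3.1. The principal eigenvalue

**Lemma 3.1.** *Consider traps of cost at most $1$.*

(a) *We have $\lambda_1\ge1/\kappa$ and $\lambda^\circ\ge4/\kappa$. If the root has one child, then $\lambda_2\ge4/\kappa$.*

(b) *The bounds on $\lambda_1$ and $\lambda^\circ$ are approached by paths.*

(c) *Suppose that the root has one child and $\lambda_1\to1/\kappa$ along a sequence of traps. Then the positive principal eigenfunctions $f$ satisfy*
$$a(\mathsf T):=\frac{\max f\,\int f\,d\mathsf m}{\int f^2d\mathsf m}\longrightarrow a_\beta.$$

*Proof.* Let $z_0=\sqrt{\vartheta(0)}$. For $|\eta|\le1$ and $z\in[0,z_0]$, define $h_\eta(z)\ge0$ by
$$\vartheta(h_\eta(z)^2)=z^2+\eta z(z_0-z),$$
and let $Q_\eta=\int_0^{z_0}h_\eta(z)\,dz$. The function $h=h_0$ is the inverse of $u\mapsto\sqrt{\vartheta(u^2)}$. Hence $Q_0=\kappa^{-1/2}$ and $h(0)=\sqrt{w_0}$.

(a) Let $f$ be an eigenfunction with eigenvalue $\lambda>0$, with or without killing. Let $\Omega$ be a component of $\{f\ne0\}$. Normalize $f$ to be positive on $\Omega$ with maximum $z_0$ there. Put
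$$X=\int_\Omega f^2d\mathsf m=\frac1{4\lambda}\int_\Omega f'^2dx,\qquad Y_\eta=\int_\Omega h_\eta(f)^2dx .$$
Choosing $w=h_\eta(f(x))^2$ in the definition of $I(1,\rho(x))$ gives
$$\int_\Omega I(1,\rho)\,dx\ge X+Y_\eta+\eta\int_\Omega f(z_0-f)\,d\mathsf m .\tag{3.3}$$
Since $f$ takes every value in $(0,z_0)$ on $\Omega$,
$$X+Y_\eta\ge2\sqrt{XY_\eta}\ge\lambda^{-1/2}\int_\Omega h_\eta(f)|f'|\,dx\ge Q_\eta\lambda^{-1/2}.\tag{3.4}$$
Taking $\eta=0$, we see that each such $\Omega$ has cost at least $(\kappa\lambda)^{-1/2}$. An eigenfunction that changes sign has two such components. This proves (a).

(b) Consider a path parametrized by $z\in[0,z_0)$ and rooted at $0$, with
$$dx=\frac{dz}{2Q_0h(z)},\qquad \rho=\frac1{|\vartheta'(h(z)^2)|}.$$
For this density, the supremum defining $I(1,\rho)$ is attained at $w=h^2$. Using $\vartheta'(h^2)hh'=z$, we find
$$\int h^2dx=\frac12,\qquad\int z^2d\mathsf m=\frac1{2Q_0}\int_0^{z_0}(-zh')\,dz=\frac12,\qquad\mathcal E(z)=\frac{Q_0^2}2 .$$
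So the cost is $1$, and the function $z$ has Rayleigh quotient $1/\kappa$. Truncate near $z_0$, approximate $\rho$ by step functions, and rescale. This gives traps of cost $1$ with $\lambda_1\to1/\kappa$. Gluing two half-scale copies at their roots gives $\lambda^\circ\to4/\kappa$.

(c) With $\eta=0$, (3.3) and (3.4) give $X+Y_0\le1$ and $2\sqrt{XY_0}\ge1-o(1)$. Thus $X\to\frac12$. For general $\eta$ they give
$$\eta\int f(z_0-f)\,d\mathsf m\le1-Q_\eta/Q_0+o(1).\tag{3.5}$$
The derivative $\partial_\eta h_\eta$ is bounded, because $h_\eta^4\asymp z_0-z$ and $|\vartheta'(h_\eta^2)|\asymp h_\eta^2$. At $\eta=0$ it equals $\frac12(z_0-z)h'$. Therefore
$$\partial_\eta Q_\eta|_{\eta=0}=\tfrac12(Q_0-z_0\sqrt{w_0})=\tfrac12Q_0(1-a_\beta).$$
Letting $\eta\to0$ from both sides in (3.5) shows that $\int f(z_0-f)\,d\mathsf m\to\frac12(a_\beta-1)$. Since $a(\mathsf T)=1+X^{-1}\int f(z_0-f)\,d\mathsf m$, the claim follows. $\square$

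### 3.2. The profile

**Proposition 3.2.** *The function $\Psi$ has the properties stated in Theorems 1 and 2.*

*Proof.* We may assume that the root has one child, by discarding the subtrees that do not contain the starting point.

By (3.1), (3.2) and the spectral theorem, the projection of $u_t$ on the eigenvalues that are at least $\sigma$ has absolute value at most
$$\Big(4RM\sup_{\lambda\ge\sigma}\lambda e^{-2\lambda t}\Big)^{1/2}\le\frac\pi2\sqrt{\kappa\sigma}\,e^{-\sigma t}\qquad\big(t\ge1/(2\sigma)\big).\tag{3.6}$$
Taking $\sigma=1/\kappa$ gives the upper bound in Theorem 2. Comparison with the principal eigenfunction gives $\max u_t\ge e^{-\lambda_1t}$. Hence $\Psi(t)\ge e^{-t/\kappa}$ for all $t\ge0$, by Lemma 3.1(b). The argument for (3.6) also gives $|\partial_tu_t|\le Ct^{-3/2}$. Together, these facts show that $\Psi$ is continuous on $[0,\infty)$.

For the tail, (3.6) with $\sigma=4/\kappa$ gives
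$$\big|\max u_t-a(\mathsf T)e^{-\lambda_1t}\big|\le\pi e^{-4t/\kappa}\qquad(t\ge\kappa/8).$$
For fixed $\gamma>0$, traps with $\lambda_1\ge1/\kappa+\gamma$ contribute $o(e^{-t/\kappa})$ by (3.6). The remaining traps have $a(\mathsf T)$ arbitrarily close to $a_\beta$ when $\gamma$ is small. Together with Lemma 3.1(b), this proves $\Psi(t)\sim a_\beta e^{-t/\kappa}$.

It remains to prove strict monotonicity. For $r>0$ let $\psi(x)=\mathbb E_xe^{-r\tau}$. Then $\mathcal E(\psi,f)+r\int\psi f\,d\mathsf m=0$ for all $f$ vanishing at the root. The choice $f=1/\psi-1$ yields $\mathcal E(\log\psi)\le rM$. By (3.1), $\psi\ge e^{-C\sqrt r}$. Choosing $r$ large in terms of $s>0$, we obtain
$$\mathbb P_x(\tau\le s)\ge e^{-C\sqrt r}-e^{-rs}=:c(s)>0.\tag{3.7}$$
The Markov property now gives $\Psi(t+s)\le(1-c(s))\Psi(t)$. $\square$

### 3.3. Discrete approximation

For points $x,y$ of a trap, let $\Gamma(x,y)$ be the length of the common part of their paths to the root. For a finite rooted tree $H$, define $\Gamma_H$ in the same way, with each edge of length $\varepsilon/L$. Give each vertex $y$ the mass $\mathsf m_H(y)=\frac{\varepsilon^2}{2L}\deg_H y$.

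We say that $H$ is *$\eta$-close* to $\mathsf T$ if there is a map $\phi:V(H)\to\mathsf T$ with $\eta$-dense image such that
$$|\Gamma_H(x,y)-\Gamma(\phi x,\phi y)|\le\eta,\qquad\Big|\int f\circ\phi\,d\mathsf m_H-\int f\,d\mathsf m\Big|\le\eta$$
for all vertices $x,y$ and all $1$-Lipschitz $f$ with $|f|\le1$.

General convergence theorems of the following kind appear in [ALW, CHK]. We give a direct proof of the version we need. Let $\gamma_1(H)$ be the least eigenvalue of $I-P$ on $H$ with killing at the root.

**Lemma 3.3.** *Fix $t>0$. Let $H_n$ be $o(1)$-close to traps $\mathsf T_n$ of bounded cost. Then*
$$\max_x\mathbb P_x^{H_n}(\tau>tt_n)=\max_xu_t(x)+o(1),\qquad \frac1{t_n\gamma_1(H_n)}=\frac1{\lambda_1}+o(1).$$
*If the masses of the $\mathsf T_n$ are bounded below, then also $t_{\rm rel}(H_n)/t_n=1/\lambda^\circ+o(1)$. In that case the worst-case distances to stationarity on $H_n$ at time $\lfloor tt_n\rfloor$ and on $\mathsf T_n$ at time $t$ differ by $o(1)$.*

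*Proof.* Let $\mathcal G$ and $\mathcal G_H$ be the integral operators with kernels $4\Gamma$ on $L^2(\mathsf m)$ and $4\Gamma_H$ on $L^2(\mathsf m_H)$. The first inverts the killed generator. The second inverts $t_n(I-P)$ with killing, because the Green function of the killed lazy walk is $2\deg(y)\,(L/\varepsilon)\Gamma_H(x,y)$. Both spectra lie in a fixed interval $[0,C]$.

For continuous $F$, the kernel of $\mathcal GF(\mathcal G)\mathcal G$ is $16\langle\Gamma(x,\cdot),F(\mathcal G)\Gamma(y,\cdot)\rangle$. Its supremum and Lipschitz constant are at most $C\|F\|_\infty$. The same supremum bound holds on $H$.

By induction on $k$, the kernels of $\mathcal G_H^k$ at $(x,y)$ and of $\mathcal G^k$ at $(\phi x,\phi y)$ differ by $o(1)$, uniformly in $x,y$. By polynomial approximation, the same holds for $\mathcal G_HF(\mathcal G_H)\mathcal G_H$ and $\mathcal GF(\mathcal G)\mathcal G$.

Take $F(z)=z^{-2}e^{-t/z}$, which gives the killed heat kernel on the trap. The discrete heat kernel corresponds to $z^{-2}(1-(t_nz)^{-1})^{\lfloor tt_n\rfloor}$. This function is uniformly within $o(1)$ of $F$ on $[1/t_n,C]$, an interval containing the nonzero spectrum of $\mathcal G_H$. Integrating over $y$ proves the first claim.

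For each fixed $k\ge2$, the traces of $\mathcal G^k$ and $\mathcal G_H^k$ differ by $o(1)$. Both operators satisfy $\|\mathcal G\|^k\le\operatorname{Tr}\mathcal G^k\le C\|\mathcal G\|^{k-2}$. Letting $k\to\infty$ shows that their norms differ by $o(1)$, which is the second claim.

For the remaining claims, replace $\mathcal G$ by $\Pi\mathcal G\Pi$, where $\Pi$ projects onto functions of mean zero, and do likewise on $H$. These operators invert the unkilled generators on such functions. Since $M$ is bounded below, their kernels are again bounded, uniformly close, and Lipschitz on the trap. The same argument compares their norms and the centered heat kernels, and hence the $L^1$ norms of the latter. $\square$

The lemma applies to arbitrary sequences. Its errors are therefore uniform over all pairs with a given bound on the cost and a given rate of closeness.

## 4. Mixing on the giant component

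### 4.1. The cost of the attached trees

We coarse-grain by leaf erasure, as in [N]. Put $D=\lceil\sqrt L/\varepsilon\rceil$. A vertex of a rooted tree is *tall* if its subtree has height at least $D$, and a tree is tall if its root is. The *skeleton* of a tall tree is its set of tall vertices.

An oriented kernel edge corresponds to a path $v_0,\dots,v_\ell$ in $G$. Its *block* is this path together with the trees attached to $v_1,\dots,v_\ell$, rooted at $v_0$. For a loop we regard $v_0$ and $v_\ell$ as distinct. The skeleton of the block consists of $v_1,\dots,v_\ell$ and the tall vertices of those trees.

In both cases, the *tuft* of a skeleton vertex $v$ consists of $v$ and the subtrees of its children outside the skeleton. Tufts have height at most $D$.

Cut the skeleton below every vertex with two or more skeleton children, and below $v_\ell$. Call the resulting paths *branches*. Cut each branch into *segments* of $D$ vertices, the last of which may be shorter. To a segment with $k$ vertices whose tufts have total size $m$, assign
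$$J(k,m)=\sup_{w\ge0}\{\varepsilon wk+\theta(w)m\}=L\,I_\varepsilon(\varepsilon k/L,\ \varepsilon^2m/L).$$
The choice $w=b/\varepsilon$ and a small fixed $w>0$ give, respectively,
$$J(k,m)\ge bk,\qquad J(k,m)\ge c(\varepsilon k+\varepsilon^2m).\tag{4.1}$$
Let $J(H)$ denote the sum of these quantities over all segments of $H$.

**Lemma 4.1.** *Let $H$ be a tall tree, or a union of blocks along a subtree of $\mathcal K$ oriented away from a root. If $J(H)=O(L)$, then $H$ is $o(1)$-close to a trap of cost at most $(1+o(1))J(H)/L$.*

*Proof.* Identify each skeleton vertex with the edge to its parent, adding a parent above the root in the case of a tall tree. Replace each segment by an edge of length $\varepsilon k/L$ and mass $\varepsilon^2m/L$. Let $\phi$ send each tuft to the position of its skeleton vertex.

Tufts have height at most $D$ and segments have length at most $D$. By (4.1), the total mass is bounded. Hence all errors in the definition of closeness are $O(\varepsilon D/L)=o(1)$.

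The $I_\varepsilon$-cost of this trap is $J(H)/L$, which settles the case of fixed $\varepsilon$. If $\beta=0$, then $\vartheta_\varepsilon\ge\vartheta_0-\varepsilon/3$ and $I_0(\ell,m)\ge m/2$. It follows that $I_\varepsilon\ge(1-\varepsilon)I_0$. $\square$

Define
$$\nu(m)=\mu\mathbf P_\mu(|\mathcal T|=m,\ \operatorname{ht}\le D),\qquad\nu_*(m)=\mu\mathbf P_\mu(|\mathcal T|=m,\ \operatorname{ht}=D).$$
By Poisson thinning, the tall and non-tall children of a vertex are independent. Hence for a plane tree $S$ in which $v$ has $j_v$ children,
$$\mu\,\mathbf P_\mu(\text{skeleton }S,\text{ tuft sizes }(m_v))=\prod_{v:\,j_v\ge1}\frac{\nu(m_v)}{j_v!}\prod_{v:\,j_v=0}\nu_*(m_v).\tag{4.2}$$
By (2.2) and (2.3), for all $w\ge0$,
$$\sum_m\nu(m)e^{\varepsilon w+\theta(w)m}\le1,\qquad\sum_m\nu_*(m)e^{\varepsilon w+\theta(w)m}\le CD^{-2}.\tag{4.3}$$

**Lemma 4.2.** *Fix $0<a<1$. A PGW($\mu$) tree satisfies $\mathbb E[e^{aJ};\,\text{tall}]=O(\varepsilon)$, and a block satisfies $\mathbb Ee^{aJ}=O(1)$.*

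*Proof.* The set $\{m:J(k,m)>x\}$ is the union over $w$ of the sets $\{m:\varepsilon wk+\theta(w)m>x\}$. Each of these is a half-line, or is empty or everything. By (4.3), each has $\nu^{*k}$-measure at most $e^{-x}$. Half-lines pointing in the same direction are nested, so
$$\nu^{*k}\{J>x\}\le2e^{-x}.$$
Put $a'=(1+a)/2$. Integrating this tail and using $J\ge bk$ gives
$$\sum_m\nu^{*k}(m)e^{aJ(k,m)}\le C_ae^{-(a'-a)bk}.$$
If one factor $\nu$ is replaced by $\nu_*$, the bound acquires a factor $CD^{-2}$.

Now sum over the length of a branch. Since $bD\to\infty$, the total weight of a branch is at most
$$\sum_{k\ge1}C_a^{1+k/D}e^{-(a'-a)bk}\le X:=C/\varepsilon .$$
For a branch ending in a leaf of the skeleton of a tall tree, the bound is $X_*:=C/(\varepsilon D^2)$. Note that $X_*=o(\varepsilon)$ and $XX_*=o(1)$.

Let $Z=\mu\mathbb E[e^{aJ};\text{tall}]$, and let $Z_r$ be the contribution of skeletons with at most $r$ generations of branches. Decomposing at the end of the first branch, (4.2) gives
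$$Z_0=0,\qquad Z_{r+1}\le X_*+X(e^{Z_r}-1-Z_r).$$
If $Z_r\le2X_*$, then $Z_{r+1}\le X_*+4XX_*^2\le2X_*$. Hence $Z\le2X_*$, which proves the first claim.

The path of a block has length $\ell$ with probability $\frac{1-\mu}\mu\mu^\ell$. It is cut at each interior vertex whose attached tree has a tall child of the root. Summing over the number $k$ of branches on the path,
$$\mathbb Ee^{aJ}\le\frac{1-\mu}\mu\sum_{k\ge1}X^k(e^Z-1)^{k-1}e^Z=O(1).\qquad\square$$

The next lemma is the matching lower bound.

**Lemma 4.3.** *Let $\mathsf T$ be a trap with $m_e>\beta\ell_e$ for every edge. There is a set $\mathcal S_n$ of plane trees, uniformly $o(1)$-close to $\mathsf T$, with*
$$\mathbf P_\mu(\mathcal S_n)\ge\varepsilon\,e^{-(I_\beta(\mathsf T)+o(1))L}.$$

*Proof.* Insert edges of zero length and mass so that the root of $\mathsf T$ has one child and every other vertex has zero or two. Fix a plane ordering. If there are $j$ leaves, then there are $2j-1$ edges.

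For an original edge, let $w_e\in(0,\infty)$ solve $|\vartheta_\beta'(w_e)|=\ell_e/m_e$. This value attains the supremum in $I_\beta(\ell_e,m_e)$. For an inserted edge, let $w_e=1$. Put $y_e=e^{-\varepsilon w_e}$. On original edges, $1/(1-y_e)\sim m_e/(\varepsilon\ell_e)$.

Let $\mathcal S_n$ consist of the trees satisfying the following conditions.

- The skeleton has the shape of $\mathsf T$. The branch for $e$ has $k_e=\lceil\ell_eL/\varepsilon\rceil+i$ vertices, for some $1\le i\le\lceil1/\varepsilon\rceil$.
- Along this branch, excluding a skeleton leaf, the first $r$ tufts have total size within $L^{3/4}\varepsilon^{-2}$ of $r/(1-y_e)$, for every $r$.
- The tuft at each skeleton leaf has size at most $L^{3/4}\varepsilon^{-2}$.

Mapping the branches linearly to the edges and collapsing the tufts shows that these trees are uniformly $o(1)$-close to $\mathsf T$.

Consider $k_e$ independent PGW($y_e$) trees. Their total size has variance $O(L\varepsilon^{-4})$. By Kolmogorov's inequality, they satisfy the second condition with probability $1-o(1)$. By (2.3), they all have height at most $D$ with probability $1-o(1)$. So by (2.2), the non-leaf vertices of this branch contribute to (4.2) a total weight of at least
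$$\exp\big(-L(w_e\ell_e+\vartheta_\beta(w_e)m_e)-o(L)\big).$$
By (2.3), and by (4.3) with $w=0$, each leaf contributes at least
$$c\mu^DD^{-2}-CD^{-2}e^{-cL^{3/4}}\ge\varepsilon^2e^{-o(L)}.$$
There are at least $\varepsilon^{-(2j-1)}$ choices for the $k_e$, and they give distinct skeletons. Multiplying these bounds proves the lemma. $\square$

The hypothesis of Lemma 4.3 loses nothing. A trap of cost at most $1$ has $m_e\ge\beta\ell_e$. Multiply its lengths by $(1-\gamma)^2$ and its masses by $1-\gamma$. The new trap has $m_e>\beta\ell_e$ and cost at most $1-\gamma$, and time is multiplied by $(1-\gamma)^3$.

### 4.2. Random walk from a good kernel vertex

Partition the edges of $G$ into *cells*. The cell of a kernel vertex is its attached tree. The cell of a kernel edge is its path together with the trees at the interior vertices. Write $|\mathfrak c|$ for the number of edges of a cell $\mathfrak c$.

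**Lemma 4.4.** *W.h.p. the following hold.*

(a) *For every connected $W\subset\mathcal K$ of volume $k$,*
$$\sum_{e\in\bar E(W)}\ell_e\le C_0(k+L)/\varepsilon,\qquad\sum_{\mathfrak c\cap W\ne\emptyset}|\mathfrak c|\le C_0(k+L)/\varepsilon^2 .$$

(b) *Every cell has diameter at most $CL/\varepsilon$. Also $\sum_{\mathfrak c}|\mathfrak c|^2\le CN\varepsilon^{-4}$, $|E(G)|\asymp N\varepsilon^{-2}$, and there are at least $cN/\varepsilon$ attached trees.*

*Proof.* Given $\mathcal K$, the cells are independent, and each lies in a block. By (4.1) and Lemma 4.2, the variables $\varepsilon\ell_e$ and $\varepsilon^2|\mathfrak c|$ have bounded exponential moments of some fixed order.

A set of volume $k$ meets at most $2k$ cells. It therefore violates (a) with probability at most $C^ke^{-cC_0(k+L)}$. There are at most $N2^k$ connected sets of volume $k$, so (a) holds for large $C_0$.

By Lemma 4.2, w.h.p. all blocks have $J\le2L$. Together with (4.1), this bounds the diameters. The rest of (b) follows from Chebyshev's inequality, since $\mathbb E\ell_e\asymp\varepsilon^{-1}$ and edge cells have mean size of order $\varepsilon^{-2}$. $\square$

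Fix a large integer $K$. Call a kernel edge *long* if $\ell_e>L/(\varepsilon K^2)$. This has probability at most $e^{-cL/K^2}$. The components of $\mathcal K$ after deletion of the long edges are called *clusters*. Let $\mathcal A$ be the union of the clusters of volume at least $K$, and call its vertices *good*.

**Lemma 4.5.** *There is $K'=K'(K)$ such that w.h.p. every component $W$ of $\mathcal K\setminus\mathcal A$ has volume at most $K'$, and $\bar E(W)$ is a tree.*

*Proof.* Let $j=\lceil2C_0K^2\rceil+1$ and $K'=jK$. Suppose that $W$ contains at least $j$ clusters. Then it contains a connected union of exactly $j$ clusters. That union has volume at most $K'$ and contains at least $j-1$ long edges. Their total length exceeds $2C_0L/\varepsilon$, contradicting Lemma 4.4(a). So $\operatorname{vol}W\le K'$.

Since $\mathcal K$ is connected, $\partial W$ is nonempty, and its edges are long. It therefore suffices to exclude connected sets $W$ of volume at most $K'$ for which $\bar E(W)$ contains both a cycle and a long edge.

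Condition on the degrees. Explore such a set from one of its vertices, using at most $K'$ pairings and a prescribed sequence of binary decisions. A cycle requires some pairing to hit a previously seen vertex. By the degree bound in (2.1), this has probability $O(L/N)$. So the expected number of sets containing a cycle in this sense is $O(L)$. Given $\mathcal K$, each of them meets a long edge with probability at most $K'e^{-cL/K^2}$. The claim follows by a union bound. $\square$

The following estimate applies isoperimetry to the level sets of a voltage, as in [BK]. As in [FR], only connected sets are needed.

**Proposition 4.6.** *For each $\delta>0$ there is $C_\delta$, independent of $K$, such that w.h.p.*
$$\mathbb E_v\tau_B\le C_\delta\,t_n/K\qquad\text{for all }v\in\mathcal A\text{ and all }B\subset V(G)\text{ with }\pi(B)\ge\delta .$$

*Proof.* Assume (2.1) and the conclusions of Lemma 4.4, and let $v\notin B$. Let $g$ be the voltage of the unit current from $v$ to $B$, with $g=0$ on $B$. For $0\le s<g(v)$ put
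$$S_s=\{g>s\},\qquad W_s=S_s\cap\mathcal K,\qquad k(s)=\operatorname{vol}W_s .$$
By the maximum principle, $S_s$ is connected and contains $v$. Hence $W_s$ is connected in $\mathcal K$, and every edge meeting $S_s$ lies in a cell meeting $W_s$. Lemma 4.4(a) gives
$$\mathbb E_v\tau_B=2\sum_y\deg(y)g(y)\le\frac C{\varepsilon^2}\int_0^{g(v)}(k(s)+L)\,ds.\tag{4.4}$$
For $0\le s'<s$, let $\tilde g=\min(\max(g,s'),s)$. Summing over the edges of $G$,
$$\sum(\nabla\tilde g)^2\le\sum\nabla\tilde g\cdot\nabla g\le s-s'.\tag{4.5}$$
By Lemma 4.4(b) and Cauchy–Schwarz, $B$ meets at least $4\delta_1N$ cells, where $\delta_1=c\delta^2$. We divide the levels $s$ into three ranges.

*Levels with $k(s)<K$.* The cluster of $v$ contains a connected set that includes $v$, has at most $K$ vertices, and has volume at least $K$. The current along any edge is at most $1$. So $g\ge g(v)-L/(\varepsilon K)$ on this set. These levels therefore have total length at most $L/(\varepsilon K)$, and they contribute at most $Ct_n/K$ to (4.4).

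*Levels with $k(s)\ge K$ and $\operatorname{vol}W_s^c>\delta_1N$.* Here (2.1) gives $|\partial W_s|\ge2c_1k(s)$, with $c_1=c_1(\delta)>0$. Suppose that $s'<s$ are two such levels and $k\le k(s)\le k(s')<(1+c_1)k$. Then at least $c_1k$ edges of $\partial W_s$ end outside $W_{s'}$. Their total length is at most $C(k+L)/\varepsilon$. By Cauchy–Schwarz and (4.5),
$$(s-s')^2\,\frac{\varepsilon(c_1k)^2}{C(k+L)}\le s-s' .$$
Thus $s-s'\le C_\delta(k+L)/(\varepsilon k^2)$. Summing over the $O_\delta(L)$ scales $k=K(1+c_1)^i$, this range contributes at most
$$C_\delta\varepsilon^{-3}\sum_k(1+L/k)^2\le C_\delta\varepsilon^{-3}(L+L^2/K^2).$$

*Levels with $\operatorname{vol}W_s^c\le\delta_1N$.* At most $2\delta_1N$ cells meet $W_s^c$. So at least $2\delta_1N$ cells contain both a vertex with $g>s$ and a vertex with $g=0$. Each has diameter at most $CL/\varepsilon$. Applying (4.5) with $s'=0$ gives $s\le C_\delta L/(\varepsilon N)$. This range contributes at most $C_\delta\varepsilon^{-3}L$.

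Adding the three contributions proves the proposition. $\square$

### 4.3. Proof of Theorem 1: the upper bound

Fix $t,\gamma>0$ and $K$. Consider the following rooted trees $U$:

- single oriented kernel edges, with loops opened up;
- trees of the form $\bar E(W)$, where $W$ is connected and $\operatorname{vol}W\le K'$, with any choice of root.

There are $O(N)$ of them. Given $\mathcal K$, the tree $H_U$ formed by the blocks of $U$ consists of at most $K'$ independent blocks. Choose $a<1$ with $a(1+\gamma)>1$. By Lemma 4.2,
$$\mathbb P\big(J(H_U)>(1+\gamma)L\big)\le Ce^{-a(1+\gamma)L}=o(1/N).$$
So w.h.p. every $H_U$ has $J(H_U)\le(1+\gamma)L$. Lemmas 4.1 and 3.3, together with scaling, then give simultaneously for all $U$
$$\max_x\mathbb P_x^{H_U}(\tau>tt_n)\le\Psi_\beta\big(t/(1+2\gamma)^2\big)+o(1).\tag{4.6}$$

Let $x$ be a vertex of $G$, and choose a cell containing it. If this cell meets a component $W$ of $\mathcal K\setminus\mathcal A$, take $U=\bar E(W)$, rooted at one of its vertices in $\mathcal A$. This is allowed by Lemma 4.5. Otherwise, take a single oriented edge whose block contains the cell.

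In both cases, the walks from $x$ on $G$ and on $H_U$ agree until they hit $\mathcal A$, and the root of $H_U$ lies in $\mathcal A$. So (4.6) also bounds $\mathbb P_x(\tau_{\mathcal A}>tt_n)$.

By Proposition 4.6 and Lemma 2.2, every $v\in\mathcal A$ has $d_v(s)\le3\delta$ for $s\ge C'_\delta t_n/K$. The strong Markov property at $\tau_{\mathcal A}$ yields, w.h.p.,
$$d\big(\lceil(t+C'_\delta/K)t_n\rceil\big)\le\Psi_\beta\big(t/(1+2\gamma)^2\big)+3\delta+o(1).$$
Let $K\to\infty$, and then $\gamma,\delta\to0$. By continuity of $\Psi_\beta$, for each $t>0$ we obtain $d(\lfloor tt_n\rfloor)\le\Psi_\beta(t)+o(1)$ w.h.p.

### 4.4. Proof of Theorem 1: the lower bound

Fix $t,\delta>0$. By the remark after Lemma 4.3 and the continuity of $\Psi_\beta$, there is a trap $\mathsf T$ with
$$I_\beta(\mathsf T)<1,\qquad m_e>\beta\ell_e\ \text{ for all }e,\qquad \max u_t\ge\Psi_\beta(t)-\delta.$$
W.h.p. there are at least $ce^L/\varepsilon$ attached trees, and they are independent. By Lemma 4.3, w.h.p. one of them, say $H$, is $o(1)$-close to $\mathsf T$.

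Let $H'$ be the set of its non-root vertices. Then $\pi(H')=O(L/N)=o(1)$. A walk started in $H'$ stays there until it hits the root of $H$. By Lemma 3.3,
$$d(\lfloor tt_n\rfloor)\ge\max_x\mathbb P_x^H(\tau>tt_n)-\pi(H')\ge\Psi_\beta(t)-\delta-o(1).$$

We have proved convergence for each $t$. It is uniform because $d$ is monotone and $\Psi_\beta$ is continuous with limits $1$ and $0$. Strict monotonicity of $\Psi_\beta$ gives the asymptotics of $t_{\rm mix}(\delta)$. Theorem 2.1 transfers these conclusions to $\mathcal C_1$. $\square$

### 4.5. Proof of Theorem 2

By Proposition 3.2, only the relaxation time remains.

Repeat the preceding construction with a trap for which $1/\lambda_1\ge\kappa_\beta-\delta$, using Lemma 3.1(b). Extend the principal eigenfunction of $H$ by zero to all of $G$. The variational characterization of the gap and Lemma 3.3 give, w.h.p.,
$$t_{\rm rel}\ge\frac{1-\pi(H')}{\gamma_1(H)}\ge(\kappa_\beta-\delta-o(1))\,t_n .$$

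Conversely, $(1-1/t_{\rm rel})^s\le2d(s)$ for all $s$ [LP, Section 12.2]. For fixed large $t$, Theorem 1 and Proposition 3.2 give $d(\lfloor tt_n\rfloor)\le2e^{-t/\kappa_\beta}$ w.h.p. Hence
$$t_{\rm rel}\le(1+o(1))\,\frac{t}{t/\kappa_\beta-\log4}\,t_n .$$
Letting $t\to\infty$ completes the proof. $\square$

## 5. Mixing on the other components

We now prove Theorem 3. Write $\kappa=\kappa_0$.

**The function $\Phi$.** Consider a trap of cost at most $1$. Let $(\varphi_j,\sigma_j)$ be its nonconstant orthonormal eigenpairs without killing, and $p_t$ its heat kernel with respect to $\mathsf m$.

A continuous function of mean zero vanishes somewhere. So (3.1) gives $\sum_j\varphi_j(x)^2/\sigma_j\le4R$, and therefore
$$\|p_t(x,\cdot)-1/M\|_1^2\le4RM\sup_{\sigma\ge4/\kappa}\sigma e^{-2\sigma t},\qquad\|\partial_tp_t(x,\cdot)\|_1^2\le Ct^{-3}.$$
Thus $\Phi$ is continuous on $(0,\infty)$, and by (3.2),
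$$\Phi(t)\le\tfrac\pi2e^{-4t/\kappa}\qquad(t\ge\kappa/8).\tag{5.1}$$
Any single trap shows that $\Phi>0$ and $\Phi(0+)=1$.

Since $p_r(y,y)\ge1/M$ for all $r$, applying (3.7) with the root moved to $y$ gives $p_s(x,y)\ge c(s)/M$. Hence $\Phi(t+s)\le(1-c(s))\Phi(t)$, and $\Phi$ is strictly decreasing. Finally, for $\delta\le\frac12$, (5.1) gives
$$\Phi^{-1}(\delta)\le\frac\kappa4\log\frac\pi{2\delta}<\kappa\log\frac1\delta\le\Psi_0^{-1}(\delta).$$

**Counting components.** In the subcritical case, put $\mu=1-\varepsilon$. This is conjugate to $1+\varepsilon'$ for some $\varepsilon'\sim\varepsilon$. So Section 4.1 applies with $\varepsilon'$ in place of $\varepsilon$, which changes $t_n$ by a factor $1+o(1)$.

W.h.p. every component under consideration has at most one cycle, $O(L/\varepsilon^2)$ vertices, and diameter $O(L/\varepsilon)$ [B, Ł1, Ł2]. For the sign $+$, this uses the duality in [Ł1].

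Uniformly for $k=O(L/\varepsilon^2)$, the expected number of vertices in tree components of size $k$ is
$$k\binom nkk^{k-2}p^{k-1}(1-p)^{k(n-k)+\binom k2-k+1}=(1+o(1))\,n\,\mathbf P_\mu(|\mathcal T|=k).\tag{5.2}$$
Here we used that $\varepsilon k^2/n$, $k^3/n^2$ and $k/n$ all tend to $0$. Given its size, a tree component rooted at a uniform vertex has the shape of a PGW tree conditioned on that size.

The same computation shows that the second factorial moment of the number of tree components with prescribed shapes, in this size range, is asymptotic to the square of the mean. There are $O(k^{k-1/2})$ connected unicyclic graphs on $k$ labelled vertices. So the expected number of unicyclic components of size $k$ in this range is $O(k^{-1}e^{-c\varepsilon^2k})$.

**The upper bounds.** Fix a small $\gamma>0$. The mixing and relaxation times of a connected graph are at most a constant times its diameter times its number of edges [NP, Corollary 4.2]. Therefore components with at most $\gamma L/\varepsilon^2$ vertices, or with diameter less than $2D$, have $t_{\rm mix}(\delta)$ and $t_{\rm rel}$ at most $C_\delta\gamma t_n$.

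W.h.p. all the remaining components are trees. Each is tall for every choice of root. By (5.2) and Lemma 4.2, the expected number of vertices which, taken as the root of such a component, give $J>(1+\gamma)L$ is at most
$$Cn\varepsilon\,e^{-a(1+\gamma)L}=o(\varepsilon^{-2}),$$
where $a<1$ is chosen with $a(1+\gamma)>1$. Each remaining component has more than $\varepsilon^{-2}$ vertices. So w.h.p. each has a root for which $J\le(1+\gamma)L$.

By Lemma 4.1, each is then $o(1)$-close to a trap of cost at most $1+2\gamma$ and mass at least $\gamma/2$. Lemma 3.3, Lemma 3.1(a) and scaling give both upper bounds on letting $\gamma\to0$.

**The lower bounds.** Fix a trap $\mathsf T$ of cost less than $1$. By (5.2) and Lemma 4.3, the expected number of tree components that belong to $\mathcal S_n$ for some choice of root and ordering is at least
$$\frac{cn\varepsilon\,e^{-(I_0(\mathsf T)+o(1))L}}{L\varepsilon^{-2}}=e^{(1-I_0(\mathsf T)-o(1))L}\to\infty .$$
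By the second moment method, such a component exists w.h.p. It has $o(\varepsilon n)$ vertices, so it is not the giant. Choose $\mathsf T$ nearly extremal for $\Phi(t)$, or for $\lambda^\circ$ as in Lemma 3.1(b), and apply Lemma 3.3. This gives both lower bounds. $\square$
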